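# The logarithmic anomaly at the Fermi level in the Hartree–Fock model of metals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hartree–Fock theory has long been expected to give a vanishing density of states at the Fermi level in every crystal with a partially filled band. We prove this for all such minimizers of the periodic Hartree–Fock functional, with no assumption on band crossings, on the regularity of the Fermi surface or on the strength of the interaction. We show that the Fermi surface is rectifiable and has finite area $\mathcal A$. The number of states per unit volume at distance at most $\varepsilon$ from the Fermi level, on either side, is asymptotic to $\mathcal A\,\varepsilon/(8\pi^2\log(1/\varepsilon))$. We also obtain the corresponding law $T/\log(1/T)$ for the entropy at low temperature, with its exact constant.

## 1. Introduction

In an ordinary metal, the density of states is positive at the Fermi level and the electronic specific heat is linear in the temperature $T$. Both facts fail for the plane-wave Hartree–Fock (HF) state of the electron gas. The exchange term makes the Fermi velocity diverge logarithmically, so the density of states vanishes at the Fermi level [3, 6]. Bardeen [5] and Wohlfarth [18] were led in this way to a specific heat of order $T/\log(1/T)$. Self-consistency matters here, since first-order perturbation theory produces a term $T\log T$ instead [14].

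In 1979, Monkhorst [16] argued that the HF density of states vanishes at the Fermi level in every crystal with a partially filled band, whatever the shape of the Fermi surface; see also [10]. The reasoning behind this prediction differentiates the exchange integral across the Fermi surface, and presupposes that this surface and the Bloch functions are regular. In a crystal, however, they are unknowns of a nonlinear problem.

The periodic HF model was put on a rigorous footing by Catto, Le Bris and Lions [7], who proved that minimizers exist. Ghimenti and Lewin [11] extended to it the "no unfilled shell" theorem of Bach, Lieb, Loss and Solovej [4]. They showed that minimizers are projectors, that the bands are Hölder continuous, and that the Fermi level is either empty or completely filled. They left open whether the Fermi level can be an eigenvalue of infinite multiplicity, in which case the Fermi "surface" would have positive volume. Compactness estimates for the periodic exchange operator were developed by Catto, Meng, Paturel and Séré [8] for the Dirac–Fock model. The translation-invariant gas at positive temperature was studied by Gontier and Lewin [13]. To our knowledge, no bound on the density of states at the Fermi level of a self-consistent HF metal has been proved.

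In this paper we prove Monkhorst's prediction for every minimizer with a partially filled band, and we find the exact rate. The leading term depends on the crystal only through the area of the Fermi surface, which we show to be finite. In particular, the Fermi level of a metal is never an eigenvalue. We also prove Bardeen's law for crystals, in integrated form.

The main difficulty is that the Fermi surface is a free boundary. For a single band, the problem resembles the unstable obstacle problem for the half-Laplacian [1], and one could try to bound the area as for stable nonlocal minimal surfaces [9]. That method uses unions and intersections of a set with its translates, and does not carry over directly to non-commuting projectors. We use instead a monotonicity formula for the operator $\log(H+i\varepsilon)$, where $H$ is the mean-field operator. This formula is insensitive to band crossings.

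Our results concern the periodic model, in which the period of the state is prescribed, although it may be any supercell. Without this constraint, metallic states may be unstable [17, 12], and we do not treat the unrestricted problem.

## 2. General setting and main results

### 2.1. Notation and functional framework

We use atomic units. Let $\mathcal L\subset\mathbb R^3$ be a lattice with unit cell $\Omega$, dual lattice $\mathcal L^*$ and Brillouin zone $\Omega^*$, and let $\mathbb T=\mathbb R^3/\mathcal L^*$. An operator $A$ on $L^2(\mathbb R^3;\mathbb C^\sigma)$ is *periodic* if it commutes with the translations of $\mathcal L$. Its Bloch fibers $A(k)$, $k\in\mathbb R^3$, act on $\mathfrak h=L^2(\mathbb R^3/\mathcal L;\mathbb C^\sigma)$ and satisfy
$$A(k+K)=e^{-iK\cdot x}A(k)e^{iK\cdot x},\qquad K\in\mathcal L^*.$$
Fibers given on a small ball $\mathbb B(p,r)$ are always extended by this rule, and by zero elsewhere. The trace per unit volume is
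$$\tau(A)=(2\pi)^{-3}\int_{\mathbb T}\operatorname{Tr}A(k)\,dk .$$

Let $\mathfrak S_2$ be the Hilbert space of periodic kernels with scalar product $\langle A,B\rangle=\tau(A^*B)$, so that
$$\|A\|^2=\frac1{|\Omega|}\int_\Omega\int_{\mathbb R^3}|A(x,y)|^2\,dx\,dy.$$
The operator norm is written $\|\cdot\|_{\rm op}$. We denote by $\delta_qA$ the operator with fibers $A(k+q)-A(k)$. Its kernel is $(e^{-iq\cdot(x-y)}-1)A(x,y)$.

Let $Z$ be the multiplication of kernels by $|x-y|$. We set
$$X(A)=\|Z^{-1/2}A\|^2,\qquad [A]^2=\|Z^{1/2}A\|^2=\frac1{2\pi^2}\int_{\mathbb R^3}\frac{\|\delta_qA\|^2}{|q|^4}\,dq. \tag{2.1}$$
The last equality follows from $\int(1-\cos q\cdot z)|q|^{-4}dq=\pi^2|z|$. By the Cauchy–Schwarz inequality,
$$|\langle A,B\rangle|\le X(A)^{1/2}[B]. \tag{2.2}$$
If $A,B\in\mathfrak S_2$ are non-negative operators with $X(A),X(B)<\infty$, then
$$\langle Z^{-1/2}A,Z^{-1/2}B\rangle=\frac1{2\pi^2(2\pi)^3}\int_{\Omega^*}\int_{\mathbb R^3}\frac{\operatorname{Tr}A(k)B(k')}{|k-k'|^2}\,dk'\,dk. \tag{2.3}$$
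To see this, insert a Gaussian cut-off in the Fourier representation of $1/|z|$ and pass to the limit.

### 2.2. The periodic Hartree–Fock model

Let $\Gamma$ be the set of periodic operators $0\le\gamma\le1$ with $\tau((1-\Delta)\gamma)<\infty$, and let $\rho_\gamma$ be the density of $\gamma$. Let $G$ be the periodic Coulomb potential with zero mean, and
$$D(\rho)=|\Omega|^{-1}\iint_{\Omega^2}G(x-y)\rho(x)\rho(y)\,dx\,dy.$$
We fix a real periodic potential $V\in L^2_{\rm loc}$ and numbers $\kappa\ge0$, $\varrho>0$. The energy and the entropy per unit volume are
$$\mathcal E(\gamma)=\tau\big((-\tfrac12\Delta+V)\gamma\big)+\tfrac\kappa2D(\rho_\gamma)-\tfrac12X(\gamma),\qquad \mathcal S(\gamma)=\tau(s(\gamma)),$$
where $s(u)=-u\log u-(1-u)\log(1-u)$. For $T\ge0$ we put $\mathcal F_T=\mathcal E-T\mathcal S$ and
$$F(T)=\inf\{\mathcal F_T(\gamma):\ \gamma\in\Gamma,\ \tau(\gamma)=\varrho\}.$$

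The model of [7, 11] has $\kappa=1$ and point nuclei, $V=-\sum_l z_lG(\cdot-R_l)$. The spin-restricted model has $\sigma=1$ and $\kappa=2$. In that case all quantities are counted per spin direction, and $\varrho|\Omega|$ is half the number of electrons per cell.

The mean-field operator is $H_\gamma=-\frac12\Delta+V+\kappa\,G*\rho_\gamma-Z^{-1}\gamma$, and
$$\mathcal E(\gamma+Q)=\mathcal E(\gamma)+\tau(H_\gamma Q)+\tfrac\kappa2D(\rho_Q)-\tfrac12X(Q). \tag{2.4}$$
Let $f(u)=(1+e^u)^{-1}$. The following lemma is standard (see [7, 11] for $T=0$). Its proof is recalled in Appendix B.

**Lemma 2.1 (Minimizers).** *For $0\le T\le1$ the infimum $F(T)$ is attained, and the minimizers have uniformly bounded kinetic energy and entropy. For each minimizer $\gamma$ there is $\mu\in\mathbb R$ such that, with $H=H_\gamma-\mu$,*
$$\gamma=f(H/T)\quad\text{if }T>0,\qquad \mathbb 1(H<0)\le\gamma\le\mathbb 1(H\le0)\quad\text{if }T=0 .$$

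Minimizers at $T=0$ are called *ground states*. For any minimizer, we write $\lambda_1(k)\le\lambda_2(k)\le\cdots$ for the eigenvalues of $H(k)$ and set
$$n(k)=\operatorname{Tr}\gamma(k),\qquad E_j=\{k\in\mathbb T:\lambda_j(k)<0\},\qquad \Sigma_j=\{k\in\mathbb T:\lambda_j(k)=0\}.$$
The integrated density of states is $\mathcal N(E)=\tau(\mathbb 1(H_\gamma\le E))$.

### 2.3. Metallic ground states and main results

**Definition 2.2 (Metals).** A ground state is *metallic* if $n$ is not almost everywhere constant. The area of its Fermi surface, counted with multiplicity, is $\mathcal A(\gamma)=\sum_j\mathcal H^2(\Sigma_j)$, where $\mathcal H^2$ is the Hausdorff measure.

**Theorem 2.3 (Density of states).** *Let $\gamma$ be a metallic ground state. Then $\mu$ is not an eigenvalue of $H_\gamma$, the sets $\Sigma_j$ are countably $\mathcal H^2$-rectifiable, and $0<\mathcal A(\gamma)<\infty$. As $\varepsilon\to0$ from either side,*
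$$\mathcal N(\mu+\varepsilon)-\mathcal N(\mu)=\Big(\frac{\mathcal A(\gamma)}{8\pi^2}+o(1)\Big)\frac{\varepsilon}{\log(1/|\varepsilon|)}.$$
*In particular, $\mathcal N$ is differentiable at $\mu$ and $\mathcal N'(\mu)=0$.*

**Theorem 2.4 (Low temperature).** *Assume that all ground states are metallic. Then $\mathcal A$ has a maximum $\mathcal A_{\max}$ on the set of ground states. As $T\to0^+$, for any choice of minimizers $\gamma_T$,*
$$F(T)=F(0)-\Big(\frac{\mathcal A_{\max}}{48}+o(1)\Big)\frac{T^2}{\log(1/T)},\qquad \mathcal S(\gamma_T)=\Big(\frac{\mathcal A_{\max}}{24}+o(1)\Big)\frac{T}{\log(1/T)}.$$

**Remark 2.5.** All ground states are metallic when $\varrho|\Omega|$ is not an integer (Corollary 4.3). Both theorems thus apply without any further hypothesis to the spin-restricted model with an odd number of electrons per cell, as for lithium, sodium or aluminium.

## 3. Sketch of proof of Theorems 2.3 and 2.4

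We reduce both theorems to one statement on the spectrum near the Fermi level.

**Definition 3.1.** Let $\gamma_*$ be a metallic ground state, with operator $H_*=H_{\gamma_*}-\mu_*$. A sequence $(\gamma_m,T_m,\varepsilon_m)$ *approaches* $\gamma_*$ if $\gamma_m$ is a minimizer at temperature $T_m$, with operator $H_m=H_{\gamma_m}-\mu_m$, and
$$0\le T_m\le\varepsilon_m,\qquad 0<\varepsilon_m\to0,\qquad\|H_m-H_*\|_{\rm op}\to0.$$

We write $\operatorname{Per}$ for the perimeter in $\mathbb T$ and $\partial^*$ for the reduced boundary. The facts we use about $BV$ functions can be found in [2, Chapter 3].

**Theorem 3.2 (Spectrum near the Fermi level).** *Let $\gamma_*$ be a metallic ground state.*

*(i) Zero is not an eigenvalue of $H_*$, and $a:=(2\pi)^{-3}\sum_j\operatorname{Per}(E_j)$ lies in $(0,\infty)$. Moreover $\partial^*E_j\subset\Sigma_j$ and $\mathcal H^2(\Sigma_j\setminus\partial^*E_j)=0$.*

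*(ii) Let $\psi$ be a piecewise continuous function with $|\psi(u)|\le Ce^{-|u|/2}$. For every sequence approaching $\gamma_*$,*
$$\frac{\log(1/\varepsilon_m)}{\varepsilon_m}\,\tau\big(\psi(H_m/\varepsilon_m)\big)\longrightarrow\pi a\int_{\mathbb R}\psi .$$

By De Giorgi's structure theorem, (i) gives the rectifiability of $\Sigma_j$ and the identity $\pi a=\mathcal A(\gamma_*)/(8\pi^2)$. Theorem 2.3 then follows from (ii), with $\gamma_m=\gamma_*$, $T_m=0$ and $\psi=\mathbb 1_{(0,1]}$ or $\mathbb 1_{(-1,0]}$.

For Theorem 2.4 we also need the next lemma, proved in Appendix B.

**Lemma 3.3 (Compactness).** *Assume that all ground states are metallic. If $\gamma_m$ are minimizers at temperatures $T_m\to0^+$, then a subsequence of $(\gamma_m,T_m,T_m)$ approaches a ground state.*

*Proof of Theorem 2.4.* Write $t=\log(1/T)$ and take a sequence of temperatures realizing $\limsup t\,\mathcal S(\gamma_T)/T$. We apply Lemma 3.3, and Theorem 3.2 with $\psi=s\circ f$, whose integral is $\pi^2/3$. The upper limit therefore equals $\mathcal A(\gamma_*)/24$ for some ground state $\gamma_*$. The function $F$ is concave and continuous on $[0,1]$, and $-\mathcal S(\gamma_T)$ is a supergradient at $T$. Hence
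$$F(0)-F(T)=\int_0^T\mathcal S(\gamma_{T'})\,dT'\le\Big(\frac{\mathcal A(\gamma_*)}{48}+o(1)\Big)\frac{T^2}t. \tag{3.1}$$

Conversely, let $\gamma$ be any ground state and consider $\gamma'=\mathbb 1(H\le1)f(H/T-b)$. The cut-off at energy $1$ is negligible, by (4.2) below. For fixed $b$, Theorem 3.2 gives $\tau(\gamma')-\varrho=(\pi ab+o(1))T/t$. We can thus choose $b=b_T\to0$ such that $\tau(\gamma')=\varrho$. Then $Q=\gamma'-\gamma$ satisfies $\tau(|Q|)=O(T/t)$, so $D(\rho_Q)=O(T^2/t^2)$ by (4.3). As $b\to0$,
$$u\big(f(u-b)-\mathbb 1(u<0)\big)-s(f(u-b))\longrightarrow-\log(1+e^{-|u|}),$$
uniformly after multiplication by $e^{|u|/2}$. The limit has integral $-\pi^2/6$. By (2.4), the inequality $X\ge0$ and Theorem 3.2,
$$F(T)-F(0)\le\tau(HQ)-T\mathcal S(\gamma')+O(T^2/t^2)=-\Big(\frac{\mathcal A(\gamma)}{48}+o(1)\Big)\frac{T^2}t .$$
Comparison with (3.1) shows that $\gamma_*$ maximizes $\mathcal A$ and gives the expansion of $F$. Finally, $\mathcal S(\gamma_T)$ lies between the difference quotients of $-F$ on $[(1-\eta)T,T]$ and on $[T,(1+\eta)T]$. Letting $T\to0$ and then $\eta\to0$ gives its asymptotics. ∎

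**Strategy for the proof of Theorem 3.2.** Let $t=\log(1/\varepsilon)$. Let $P_1$ and $P_2$ be the values of $[\,\cdot\,]^2$ on the real and imaginary parts of a truncation $L$ of $-\log(H+i\varepsilon)$. The derivative of $P=P_1+P_2$ in $t$ is at most $2\sqrt{\pi\nu U}$, where $\nu$ is the density of states at scale $\varepsilon$ and $U=\varepsilon\|ZL\|^2$. Up to lower-order terms, minimality gives $\nu\le P_1/t^2$ and the self-consistent equation gives $\pi U\le P_2$. The constants combine exactly into $P'\le P/t$. This bounds both the density of states and the perimeter of the Fermi sea. The limit of $P/t$ is then identified, and a matching lower bound comes from the modulus of continuity of the bands.

**Organization of the paper.** Section 4 contains estimates valid for all minimizers. In Section 5 we exploit minimality. The monotonicity formula is proved in Section 6, and Theorem 3.2 in Section 7.

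## 4. Fundamental estimates

### 4.1. Spectral properties of the mean-field operator

The next lemma is proved in Appendix A, by separating the singularities of the exchange kernel in momentum and in position as in [11, 8]. Its first bound is a variant of [8, Lemma 4.5]. In the second, the value $1/\pi$ of the constant is essential.

**Lemma 4.1 (The exchange operator).** *If $A=A^*\in\mathfrak S_2$ and $\|A\|_{\rm op}\le1$, then*
$$\|Z^{-1}A\|_{\rm op}\le C\big(\|A\|^{1/2}+\|\sqrt{-\Delta}\,A\|\big).$$
*If $\gamma\in\Gamma$ and $|q|\le1$, then*
$$\|\delta_qZ^{-1}\gamma\|_{\rm op}\le\frac{|q|}\pi\log\frac1{|q|}+C|q|\big(1+\|\sqrt{-\Delta}\,\gamma\|\big).$$

Let $\gamma$ be a minimizer with $0\le T\le1$. By Lemmas 2.1 and 4.1, $H_\gamma$ is a uniformly bounded perturbation of $-\frac12\Delta+V$. Also, $V$ is $\Delta$-bounded with relative bound zero. The constraint $\tau(\gamma)=\varrho$ then forces $\mu$ to be uniformly bounded, and $\lambda_j(k)\ge cj^{2/3}-C$. Set
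$$\Pi=\mathbb 1(H\le1).$$
For $k$ in a fixed bounded neighborhood of $\Omega^*$ and $0<\varepsilon\le1$, it follows that
$$\operatorname{rank}\Pi(k)+\|(1-\Delta)\Pi(k)\|_{\rm op}+\operatorname{Tr}\big((1-\Delta)\gamma(k)\big)+\operatorname{Tr}s(\gamma(k))\le C, \tag{4.1}$$
$$\tau\big((1-\Pi)e^{-H/(2\varepsilon)}\big)\le C\varepsilon^2. \tag{4.2}$$
By (4.1) and Sobolev's inequality, every self-adjoint periodic $Q=\Pi Q\Pi$ satisfies
$$\|\rho_Q\|_\infty\le C\tau(|Q|),\qquad D(\rho_Q)\le C\tau(|Q|)^2. \tag{4.3}$$

Let $\omega(h)=\frac h\pi\log\frac1h+Ch$, with $C$ large. Only a bounded number $j_0$ of bands meet $(-\infty,1]$. Let $|q|\le1$, and let $u$ be in the span of the first $j_0$ eigenvectors of $H(k)$. Lemma 4.1 and the min-max principle give
$$\|(H(k+q)-H(k))u\|\le\omega(|q|)\|u\|,\qquad|\lambda_j(k+q)-\lambda_j(k)|\le\omega(|q|)\quad(j\le j_0). \tag{4.4}$$

If $\gamma$ is a metallic ground state, then
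$$\mathcal N(\mu-\varepsilon)<\varrho<\mathcal N(\mu+\varepsilon)\qquad\text{for all }\varepsilon>0. \tag{4.5}$$
Otherwise, for some small $\varepsilon$, we would have $\gamma=\mathbb 1(H\le\pm\varepsilon)$, and $H$ would have no spectrum strictly between $0$ and $\pm\varepsilon$. Since the bands are continuous and $\mathbb T$ is connected, $n$ would be constant. In particular, the Fermi level of a metallic ground state is unique.

### 4.2. The exchange energy on small balls

**Lemma 4.2.** *There are $r_0>0$ and self-adjoint finite-rank operators $M_1,\dots,M_{l_0}$ on $\mathfrak h$, independent of the minimizer, such that the following holds for $p\in\Omega^*$ and $r\le r_0$.*

*(a) If $k\in\mathbb B(p,r)$ and $S=S^*=\Pi(k)S\Pi(k)$, then $\operatorname{Tr}|S|\le C\sum_l|\operatorname{Tr}M_lS|$. If also $S\ge0$, then $\operatorname{Tr}S\le2\operatorname{Tr}M_1S$.*

*(b) If $Q\in\mathfrak S_2$ and $Q(k)=0$ for $r<|k-p|<2r$, then*
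$$\Big|\int_{\mathbb B(p,r)}\operatorname{Tr}M_lQ(k)\,dk\Big|^2\le Cr^2X(Q).$$

*Proof.* By (4.1), there is a finite-rank spectral projector $M_1$ of $-\Delta$ with $\|(1-M_1)\Pi(k)\|_{\rm op}\le1/4$. Then $\operatorname{Tr}|S-M_1SM_1|\le\frac12\operatorname{Tr}|S|$. Completing $M_1$ to a basis of the self-adjoint operators on its range, we get (a).

For (b), let $B(k)=\chi((k-p)/r)M_l$, where $\chi$ is smooth, equals $1$ on $\mathbb B(0,1)$ and is supported in $\mathbb B(0,2)$. Then $\|\delta_qB\|^2\le C\min(r^3,r|q|^2)$, so $[B]^2\le Cr^2$. We conclude by (2.2). ∎

The following argument is that of [11].

**Corollary 4.3.** *If $\varrho|\Omega|\notin\mathbb N$, every ground state is metallic.*

*Proof.* Otherwise $n=\varrho|\Omega|$ a.e. Then $S=\gamma-\gamma^2$ satisfies $HS=0$, and $S(k)\ne0$ for a.e. $k$. Fix two distinct points $p_1,p_2\in\mathbb T$. Let $Q=(\theta_1\mathbb 1_{\mathbb B(p_1,r)}-\theta_2\mathbb 1_{\mathbb B(p_2,r)})S$, with $\theta_1,\theta_2\in(0,1]$ chosen so that $\tau(Q)=0$. We have $\gamma+Q\in\Gamma$. Minimality, (2.4), (4.3) and Lemma 4.2 give
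$$0<X(Q)\le C\tau(|Q|)^2\le Cr^2X(Q),$$
which is absurd for small $r$. ∎

## 5. Consequences of minimality

In Sections 5 and 6, $\gamma$ is a minimizer at a temperature $T\in[0,T_0]$. We assume that a smooth vector field $v$ on $\mathbb T$ satisfies
$$\Big|\int_{\mathbb T}n\operatorname{div}v\,dk\Big|\ge1. \tag{5.1}$$
For a ground state, such a field exists exactly when the state is metallic. All constants, including the small numbers $T_0$ and $r_0$, depend only on the model and on $v$.

### 5.1. Relaxing the charge constraint

We use a volume-fixing deformation, as is customary in isoperimetric problems.

**Lemma 5.1.** *Let $\gamma'\in\Gamma$ be such that $Q=\gamma'-\gamma$ satisfies $Q=\Pi Q\Pi$. Set $\zeta=\tau(|Q|)+T\tau(|s(\gamma')-s(\gamma)|)$. Then*
$$X(Q)\le2\tau(HQ)+2T\big(\mathcal S(\gamma)-\mathcal S(\gamma')\big)+C\zeta^2.$$

*Proof.* For small $|\theta|$, let $\Phi_\theta(k)=k+\theta v(k)$, with Jacobian $J_\theta$. Define $\gamma'_\theta\in\Gamma$ by $\gamma'_\theta(\Phi_\theta(k))=\gamma'(k)$, and put
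$$N(\theta,\gamma')=\tau(\gamma'_\theta),\qquad\Psi(\theta,\gamma')=\mathcal F_T(\gamma'_\theta).$$
We change variables in all the integrals over $k$. The trace, density, entropy and kinetic energy acquire the weight $J_\theta$, and $-i\nabla+k$ becomes $-i\nabla+\Phi_\theta(k)$. In the expression (2.3) of the exchange energy, the non-negative integrand is multiplied by
$$J_\theta(k)J_\theta(k')\,\frac{|k-k'|^2}{|\Phi_\theta(k)-\Phi_\theta(k')|^2}.$$
This factor and its derivatives in $\theta$ are bounded uniformly in $k$ and $k'$. By (4.1), $N$ and $\Psi$ are therefore bounded in $C^2$ as functions of $\theta$, uniformly in $\gamma'$. Moreover
$$|\partial_\theta N(0,\gamma')-\partial_\theta N(0,\gamma)|+|\partial_\theta\Psi(0,\gamma')-\partial_\theta\Psi(0,\gamma)|\le C\zeta. \tag{5.2}$$
For all terms except the exchange, (5.2) follows from (4.1) and the definition of $\zeta$. For the exchange, note that $\gamma$ and $\gamma'$ are at most $\bar\gamma=\gamma+\Pi$, so
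$$|\operatorname{Tr}\gamma'(k)\gamma'(k')-\operatorname{Tr}\gamma(k)\gamma(k')|\le\operatorname{Tr}|Q(k)|\bar\gamma(k')+\operatorname{Tr}\bar\gamma(k)|Q(k')|.$$
By (2.3) and Lemma 4.1, its contribution is at most $C\tau(|Q|Z^{-1}\bar\gamma)\le C\tau(|Q|)$.

By (5.1), $|\partial_\theta N(0,\gamma)|\ge(2\pi)^{-3}$. Hence $\mu'=\partial_\theta\Psi(0,\gamma)/\partial_\theta N(0,\gamma)$ is bounded. If $\zeta$ is small, there is $|\theta|\le C\zeta$ such that $N(\theta,\gamma')=\varrho$. Minimality, Taylor's formula and (5.2) then give
$$\mathcal F_T(\gamma)-\mu'\tau(\gamma)\le(\Psi-\mu'N)(\theta,\gamma')\le\mathcal F_T(\gamma')-\mu'\tau(\gamma')+C\zeta^2. \tag{5.3}$$
If $\zeta$ is not small, the inequality between the outer terms still holds, since the energies involved are bounded.

It remains to check that $\mu'=\mu$. If $T>0$, take $Q=\eta\Pi$ with $\eta\to0$ of either sign. The first-order term in (5.3) is $\eta(\mu-\mu')\tau(\Pi)$, and $\tau(\Pi)>0$ by (4.2) when $T_0$ is small.

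If $T=0$, replace $Q$ by $\eta Q$ and let $\eta\to0^+$. This gives $\tau((H+\mu-\mu')Q)\ge0$. The two choices $Q=\mathbb 1(H\le\pm\varepsilon)-\gamma$ are non-zero by (4.5), and they yield $|\mu-\mu'|\le\varepsilon$ for every $\varepsilon\in(0,1)$.

The lemma now follows from (5.3), (2.4) and (4.3). ∎

### 5.2. A bound on the density of states

For $0<\varepsilon\le1$ we write $t=\log(1/\varepsilon)$ and define
$$g(t)=\varepsilon^{-1}\tau\big(\phi(H/\varepsilon)\big),\qquad\phi(u)=\tfrac52(1-|u|)_+^4.$$
Note that $\int\phi=1$. We abbreviate $\mathcal S(\gamma)$ by $\mathcal S$.

**Proposition 5.2.** *Let $B=\psi(H)\in\mathfrak S_2$, where $\psi$ is real and $\psi\ge1$ on $[-\varepsilon,\varepsilon]$. Then, for $0<r\le r_0$,*
$$g(t)\le(1+Cr^2)\big([B]^2+Cr^{-1}\|B\|^2\big)+CT\mathcal S\,\varepsilon^{-2}.$$

*Proof.* For $p\in\mathbb T$, let $\chi_p(k)=(1-\operatorname{dist}(k,p)/r)_+$ and $W(k)=\mathbb 1(|H(k)|<\varepsilon\chi_p(k))$. The projector $W$ commutes with $\gamma$. Put $Q_+=(1-\gamma)W$ and $Q_-=\gamma W$.

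Lemma 5.1 applies to $\gamma'=\gamma\pm Q_\pm$, with $s(\gamma')=s(\gamma)(1-W)$ and $\zeta\le2\tau(W)$. Adding the two inequalities, we find
$$X(Q_+)+X(Q_-)\le2\tau(|H|W)+4T\tau(s(\gamma)W)+C\tau(W)^2.$$
Since $W=Q_++Q_-$, Lemma 4.2 bounds the last term by $Cr^2(X(Q_+)+X(Q_-))$. Set $\beta=1-Cr^2$, which is at least $1/2$ if $r_0$ is small. By (2.2),
$$\varepsilon\,\tau(\chi_pW)\le\sum_\pm\langle Q_\pm,\varepsilon\chi_pB\rangle\le\frac\beta2\sum_\pm X(Q_\pm)+\frac{\varepsilon^2}\beta[\chi_pB]^2.$$
Combining these bounds gives
$$\tau\big((\varepsilon\chi_p-|H|)_+\big)\le\frac{\varepsilon^2}\beta[\chi_pB]^2+2T\tau\big(s(\gamma)\mathbb 1(\chi_p>0)\big). \tag{5.4}$$

We integrate (5.4) against $c_r\,dp$, where $c_r=15/(2\pi r^3)$. One computes
$$c_r\int\chi_p(k)^2\,dp=1,\qquad c_r\int(\varepsilon\chi_p(k)-|x|)_+\,dp=\varepsilon\,\phi(x/\varepsilon).$$
The left side of (5.4) thus gives $\varepsilon^2g(t)$, and its last term gives at most $CT\mathcal S$. As in the localization formula of [15], expanding the square yields
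$$c_r\int\|\delta_q(\chi_pB)\|^2dp=\|\delta_qB\|^2+\langle B,B+\delta_qB\rangle\;c_r\!\int|\chi_p(q)-\chi_p(0)|^2dp .$$
The last term is at most $C\|B\|^2\min(1,|q|^2/r^2)$. By (2.1), we get $c_r\int[\chi_pB]^2dp\le[B]^2+Cr^{-1}\|B\|^2$. ∎

### 5.3. The direct gap

**Lemma 5.3.** *Assume that $T=0$ and $\gamma=\mathbb 1(H<0)$. Let $\operatorname{gap}(k)=\lambda_{n(k)+1}(k)-\lambda_{n(k)}(k)$, with value $+\infty$ if $n(k)=0$. Then*
$$\int_{\mathbb T}\frac{dk}{\operatorname{gap}(k)}<\infty.$$

*Proof.* Fix a ball $\mathbb B(p,r)$ and $\eta>0$. Let $b=(\operatorname{gap}+\eta)^{-1}$ on the part of the ball where $\operatorname{gap}<1$, and $b=0$ elsewhere. Where $b>0$, choose measurable normalized eigenvectors $u(k)$ and $u'(k)$ for $\lambda_{n(k)}(k)$ and $\lambda_{n(k)+1}(k)$. Both lie in the range of $\Pi(k)$.

Let $S=|u\rangle\langle u'|+|u'\rangle\langle u|$. By Lemma 4.2(a), there is $l$ such that $\int b\,|\operatorname{Tr}M_lS|\ge c\int b$. Changing the sign of $u'(k)$ where necessary, we may assume $\operatorname{Tr}M_lS\ge0$.

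Define $\gamma'$ by replacing the occupied vector $u$ by $\cos(\theta b)u+\sin(\theta b)u'$. Then $Q=\theta bS+O(\theta^2)$, and
$$\tau(HQ)\le C\theta^2\int b^2\operatorname{gap}\le C\theta^2\int b.$$
We apply Lemmas 4.2(b) and 5.1, divide by $\theta^2$ and let $\theta\to0$. This gives
$$cr^{-2}\Big(\int b\Big)^2\le C\int b+C\Big(\int b\Big)^2 .$$
For a fixed small $r$, we obtain $\int b\le C$. Let $\eta\to0$ and cover $\mathbb T$ by finitely many balls. ∎

## 6. A monotonicity formula

We consider $0\le t\le t_T:=\log(1/T)$, that is, $T\le\varepsilon\le1$. If $T=0$, all $t\ge0$ are allowed. Define
$$\ell(x)=\int_{\min(x,1)}^1\frac{du}{u+i\varepsilon},\qquad L=\ell(H)=B-i\pi\Theta,$$
where
$$B=\frac\Pi2\log\frac{1+\varepsilon^2}{H^2+\varepsilon^2},\qquad\Theta=\vartheta(H),\qquad\vartheta(x)=\frac1\pi\int_{\min(x,1)}^1\frac{\varepsilon\,du}{u^2+\varepsilon^2}.$$
These operators depend on $t$, and so do the quantities
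$$P_1=[B]^2,\qquad P_2=\pi^2[\Theta]^2,\qquad P=[L]^2=P_1+P_2,\qquad U=\varepsilon\|ZL\|^2.$$
There is no cross term in $P$, because $Z$ preserves self-adjointness.

### 6.1. A sum rule

The next estimate is a version of the Thomas–Reiche–Kuhn sum rule. It is here that the exact form of the exchange operator enters.

**Lemma 6.1.** *We have $\|ZL\|\le C/\varepsilon$ and $U\le3\pi\,\tau(\Theta)+\pi\langle Z\Theta,\gamma\rangle$.*

*Proof.* The Cauchy–Schwarz inequality gives
$$|\ell(x)-\ell(x')|^2\le\frac\pi\varepsilon(x'-x)\big(\vartheta(x)-\vartheta(x')\big).$$
Let $(u_j)$ and $(u'_{j'})$ be eigenbases of $H(k)$ and $H(k+q)$. We take $x=\lambda_j(k)$ and $x'=\lambda_{j'}(k+q)$, multiply by $|\langle u_j,u'_{j'}\rangle|^2$ and sum. The sums converge absolutely, since the fibers of $\Theta$ have finite rank and those of $H$ have a common domain. We obtain
$$\frac\varepsilon\pi\operatorname{Tr}|L(k+q)-L(k)|^2\le\operatorname{Tr}\big[(H(k+q)-H(k))(\Theta(k)-\Theta(k+q))\big].$$
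After integration in $k$ and a translation, the right side becomes $\tau(\Theta(\delta_qH+\delta_{-q}H))$. Let $e_q$ be the multiplication of kernels by $|e^{iq\cdot(x-y)}-1|$. Then $\delta_qH+\delta_{-q}H=|q|^2+e_q^2Z^{-1}\gamma$, and therefore
$$\frac\varepsilon\pi\|\delta_qL\|^2\le|q|^2\tau(\Theta)+\langle\Theta,e_q^2Z^{-1}\gamma\rangle. \tag{6.1}$$
The last term is at most $|q|\,\|\delta_qL\|\,\|\gamma\|$. Hence $\|\delta_qL\|\le C|q|/\varepsilon$, and Fatou's lemma gives the first claim.

For the second, take $q$ of length $h$ along each coordinate axis in (6.1). Add the three inequalities, divide by $h^2$ and let $h\to0$, using dominated convergence. ∎

### 6.2. A priori bounds

Let
$$\phi_1(u)=\frac1{\pi(1+u^2)},\qquad\phi_2(u)=\frac1u\int_0^u(\phi_1-\phi).$$
Since $\phi_1$ and $\phi$ are even and have the same integral, $|\phi_2|\le C\phi_1$. We set
$$\nu(t)=\varepsilon^{-1}\tau\big(\Pi\,\phi_1(H/\varepsilon)\big),\qquad\xi(t)=\varepsilon^{-1}\tau\big(\Pi\,\phi_2(H/\varepsilon)\big).$$
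The identity $(u\phi_2)'=\phi_1-\phi$ gives
$$\xi'=\nu-g,\qquad|\xi|\le C\nu. \tag{6.2}$$

**Lemma 6.2.** *Let $\alpha\in\{0,1\}$, and assume that $g(t)\le C(1+t)^{-\alpha}+CT\mathcal S\varepsilon^{-2}$ on $[0,t_T]$. Then, on this interval,*
$$\nu(t)\le C(1+t)^{-\alpha},\qquad T\mathcal S\varepsilon^{-2}\le C(T/\varepsilon)^2(1+t)^{-\alpha}.$$

*Proof.* For all real $x$,
$$\frac\varepsilon{x^2+\varepsilon^2}\le C\varepsilon+C\varepsilon\int_\varepsilon^1\phi(x/u)\frac{du}{u^3}.$$
This is clear if $M=\max(|x|,\varepsilon)\ge1/4$. Otherwise it suffices to integrate over $[2M,4M]$. Consequently
$$\nu(t)\le Ce^{-t}+C\int_0^te^{t'-t}g(t')\,dt'\le C(1+t)^{-\alpha}+CT\mathcal S\varepsilon^{-2}.$$
This proves the lemma if $T=0$.

Let $T>0$ and $1\le\Lambda\le1/T$. We use $s\circ f\le C\phi_1$, the bound (4.2), and $\nu(t_T)\le\Lambda\,\nu(t_T-\log\Lambda)$. They give
$$\mathcal S\le CT\nu(t_T)+CT^2\le C_\Lambda T(1+t_T)^{-\alpha}+C\Lambda^{-1}\mathcal S.$$
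Fix $\Lambda$ large, which is possible if $T_0$ is small. Then $\mathcal S\le CT(1+t_T)^{-\alpha}$, and both claims follow. ∎

The hypothesis of Lemma 6.2 holds with $\alpha=0$. This is trivial for $\varepsilon\ge1/2$. For $\varepsilon\le1/2$, apply Proposition 5.2 with $r=r_0$ to three times the operator $B$ of parameter $1/2$, whose norms are bounded by Lemma 6.1. Thus
$$\nu\le C,\qquad T\mathcal S\le CT^2. \tag{6.3}$$

On the spectrum of $H$ below $1$, we have
$$|\partial_\varepsilon\ell(x)|^2=\frac{(1-x)^2}{(1+\varepsilon^2)(x^2+\varepsilon^2)}\le\frac{1+C|x|}{x^2+\varepsilon^2}.$$
By the Cauchy–Schwarz inequality, $\tau(\Pi\,\varepsilon|H|/(H^2+\varepsilon^2))\le C\sqrt{\varepsilon\nu}$. Therefore
$$\varepsilon\|\partial_\varepsilon L\|^2\le\pi\nu+C\sqrt\varepsilon,\qquad\|L\|\le C, \tag{6.4}$$
where the second bound follows from the first by integration in $\varepsilon$.

On the same part of the spectrum, $|\vartheta(x)-\mathbb 1(x<0)|$ and $e^{-|x|/\varepsilon}$ are at most $C\varepsilon(x^2+\varepsilon^2)^{-1/2}$. Let $\widehat\gamma=\mathbb 1(H<0)$. Since $T\le\varepsilon$, we have $|\gamma-\widehat\gamma|\le e^{-|H|/\varepsilon}$. Together with (4.2), this gives
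$$\|\gamma-\Theta\|^2+\|\widehat\gamma-\Theta\|^2\le C\varepsilon\nu+C\varepsilon^2. \tag{6.5}$$

### 6.3. The differential inequality

Let $t_0=\max(2,r_0^{-2})$ and $t_0\le t\le t_T$. We combine three inequalities.

First, $L$ is a $C^1$ function of $\varepsilon$ with values in $\mathfrak S_2$. The function $ZL$ is locally bounded, hence weakly continuous. It follows that $P$ is $C^1$, with $\partial_\varepsilon P=2\operatorname{Re}\langle\partial_\varepsilon L,ZL\rangle$. By (6.4), for every $\eta\in(0,1]$,
$$P'(t)\le2\sqrt{(\pi\nu+C\sqrt\varepsilon)\,U}\le\eta t\nu+\frac{\pi U}{\eta t}+Ct\sqrt\varepsilon. \tag{6.6}$$

Second, $\operatorname{Re}\ell\ge t-1$ on $[-\varepsilon,\varepsilon]$. Proposition 5.2, applied to $B/(t-1)$ with $r=t^{-1/2}$, gives
$$t^2g\le P_1+Ct^{-1/2}P+C\sqrt t+Ct^2T\mathcal S\varepsilon^{-2}. \tag{6.7}$$

Third, (6.3) and (6.5) imply $|\langle Z\Theta,\gamma-\Theta\rangle|\le C\sqrt U$. Lemma 6.1 then yields $\pi U\le P_2+C+C\sqrt U$, and so
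$$\pi U\le P_2+Ct^{-1/2}P+C\sqrt t. \tag{6.8}$$

**Proposition 6.3 (Almost monotonicity).** *For $t_0\le t_1\le t\le t_T$, we have $P+U\le Ct$ and $\nu\le C/t$, as well as*
$$\frac{P(t)}t\le\frac{P(t_1)}{t_1}+\frac C{\sqrt{t_1}}, \tag{6.9}$$
$$t\,g(t)\le\frac{P(t)-P_2(t)}t+\frac C{\sqrt t}+C\frac{T^2}{\varepsilon^2}. \tag{6.10}$$

*Proof.* Let $y=P/t-\xi$. Using (6.2) and (6.6) with $\eta=1$, and then (6.7) and (6.8), we obtain
$$y'\le g+\frac{\pi U-P}{t^2}+C\sqrt\varepsilon\le Ct^{-3/2}\Big(1+\frac Pt\Big)+CT\mathcal Se^{2t}. \tag{6.11}$$
By (6.3), $\xi$ is bounded and the last term has a bounded integral over $[t_0,t_T]$. Also $P(t_0)\le C$ by Lemma 6.1. Gronwall's lemma gives $P\le Ct$, and (6.8) gives $U\le Ct$.

Now (6.7) shows that Lemma 6.2 applies with $\alpha=1$. Hence $\nu+|\xi|\le C/t$ and $T\mathcal S\varepsilon^{-2}\le C(T/\varepsilon)^2/t$. Inserting these bounds in (6.7) gives (6.10). Integrating (6.11) from $t_1$ to $t$ gives (6.9). ∎

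**Corollary 6.4.** *Let $t_0\le t\le t_T$ and $h=\varepsilon/t$. Then $\|\delta_q\widehat\gamma\|^2\le Ch$ for $|q|=h$, and*
$$P_2(t)^{1/2}=\Big(\frac12\int_{h<|q|<1}\frac{\|\delta_q\widehat\gamma\|^2}{|q|^4}\,dq\Big)^{1/2}+O(1).$$

*Proof.* Proposition 6.3 and (6.5) give $\|\delta_q\Theta\|^2\le C|q|^2/h$ and $\|\widehat\gamma-\Theta\|^2\le Ch$. This proves the first claim.

In the integral (2.1) for $[\Theta]^2$, the regions $|q|<h$ and $|q|>1$ contribute $O(1)$. On the remaining region, replacing $\Theta$ by $\widehat\gamma$ changes the square root of the integral by at most $Ch^{-1/2}\|\widehat\gamma-\Theta\|\le C$. ∎

## 7. Proof of Theorem 3.2

### 7.1. The perimeter and the limit of $P/t$

In this subsection $\gamma=\gamma_*$ and $T=0$, and we fix $v$ satisfying (5.1). Since $\nu$ is bounded, $\tau(\mathbb 1(H=0))=0$. So zero is not an eigenvalue, $|\Sigma_j|=0$, $\gamma=\widehat\gamma$, and $n=\sum_j\mathbb 1_{E_j}$ a.e. Set
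$$\alpha_+=\operatorname{Tr}\gamma(k+q)(1-\gamma(k)),\qquad\alpha_-=\operatorname{Tr}\gamma(k)(1-\gamma(k+q)).$$
Then $n(k+q)-n(k)=\alpha_+-\alpha_-$, and
$$\operatorname{Tr}\big(\gamma(k+q)-\gamma(k)\big)^2=\alpha_++\alpha_-=|n(k+q)-n(k)|+2\min(\alpha_+,\alpha_-). \tag{7.1}$$
By Corollary 6.4, $\|\delta_qn\|_{L^1}\le C|q|$ for small $q$. Hence $n\in BV(\mathbb T)$. The sets $E_j$ are nested, so the coarea formula gives $|Dn|(\mathbb T)=\sum_j\operatorname{Per}(E_j)$. Since $n$ is not constant, $0<a<\infty$.

**Lemma 7.1.** *As $t\to\infty$, $P_2/t\to\pi a$, and $P/t$ converges to a limit $P_\infty\le2\pi a$.*

*Proof.* We insert (7.1) in Corollary 6.4. For a unit vector $\mathbf e$, the quotient $\|\delta_{r\mathbf e}n\|_{L^1}/r$ is at most $|D_{\mathbf e}n|(\mathbb T)$ and converges to it as $r\to0$. Moreover
$$\int_{\mathbb S^2}|D_{\mathbf e}n|(\mathbb T)\,d\mathbf e=2\pi|Dn|(\mathbb T).$$
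As $\log(1/h)\sim t$, the term $|\delta_qn|$ contributes $\pi at+o(t)$.

We show that the other term contributes $o(t)$. With the notation of Lemma 6.1,
$$\big(\lambda_{j'}(k+q)-\lambda_j(k)\big)\langle u_j,u'_{j'}\rangle=\langle u_j,(H(k+q)-H(k))u'_{j'}\rangle.$$
In the sum defining $\alpha_+$, the energy difference is at least $\lambda_{n(k)+1}(k)$ in absolute value. In that defining $\alpha_-$, it is at least $|\lambda_{n(k)}(k)|$. By (4.1), (4.4) and Bessel's inequality,
$$\min(\alpha_+,\alpha_-)\le C\min\Big(1,\frac{\omega(|q|)^2}{\operatorname{gap}(k)^2}\Big).$$
We have $\omega(r)\le Ctr$ on $[h,1]$, and $\omega(r)/r$ is square integrable on $(0,1)$. Thus
$$\frac1t\int_h^1\min\Big(1,\frac{\omega(r)^2}{\operatorname{gap}(k)^2}\Big)\frac{dr}{r^2}\le C\min\Big(\frac1{\operatorname{gap}(k)},\frac1{t\operatorname{gap}(k)^2}\Big).$$
The integral in $k$ of the right side tends to zero, by Lemma 5.3 and dominated convergence. Hence $P_2/t\to\pi a$.

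The limit $P_\infty$ exists by (6.9). By (6.8) and (6.10),
$$\limsup\frac{\pi U}t\le\pi a,\qquad\limsup t\,g\le P_\infty-\pi a.$$
Now write $\nu=g+\xi'$ in (6.6), integrate from $t_0$ to $t$, and divide by $t$. Since $|\xi|\le C/t$, an integration by parts gives $\int_{t_0}^tt'\xi'(t')\,dt'=O(\log t)$. In the limit, for $0<\eta<1$,
$$P_\infty\le\eta(P_\infty-\pi a)+\frac{\pi a}\eta,\qquad\text{that is,}\qquad P_\infty\le\pi a\,\frac{1+\eta}\eta.$$
We let $\eta\to1$. ∎

### 7.2. Upper bound along an approaching sequence

Let $(\gamma_m,T_m,\varepsilon_m)$ approach $\gamma_*$, and set $t_m=\log(1/\varepsilon_m)$. Quantities attached to $\gamma_m$ carry an index $m$, and the others refer to $\gamma_*$. The bands $\lambda_{j,m}$ converge uniformly to $\lambda_j$, and $|\Sigma_j|=0$. Hence both $n_m$ and $\widehat n_m=\operatorname{Tr}\widehat\gamma_m(\cdot)$ converge to $n$ in $L^1$. For large $m$, (5.1) therefore holds with the field $2v$, and Section 6 applies with constants independent of $m$.

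At fixed $t$, we have $L_m\to L$ in $\mathfrak S_2$, because $\ell$ is continuous and the ranks are bounded. Lemma 6.1 then gives
$$|P_m(t)-P(t)|\le\|L_m-L\|\,\big(\|ZL_m\|+\|ZL\|\big)\longrightarrow0.$$
By (6.9) and Lemma 7.1, it follows that $\limsup P_m(t_m)/t_m\le2\pi a$.

Next, (7.1) holds for $\widehat\gamma_m$ and $\widehat n_m$. Put $h_m=\varepsilon_m/t_m$ and substitute $q=h_m^u\mathbf e$. Then
$$\frac12\int_{h_m<|q|<1}\frac{\|\delta_q\widehat\gamma_m\|^2}{|q|^4}dq\ge\frac{\log(1/h_m)}{2(2\pi)^3}\int_{\mathbb S^2}\int_0^1\frac{\|\delta_{h_m^u\mathbf e}\widehat n_m\|_{L^1}}{h_m^u}\,du\,d\mathbf e .$$
For each $u>0$ and each $\mathbf e$, the difference quotients converge to $D_{\mathbf e}n$ as distributions. Lower semicontinuity of the total variation, Fatou's lemma and Corollary 6.4 give $\liminf P_{2,m}(t_m)/t_m\ge\pi a$.

These two bounds remain true when $\varepsilon_m$ is replaced by $\Lambda\varepsilon_m$, for any fixed $\Lambda\ge1$. Thus (6.10) yields
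$$\limsup_{m\to\infty}\ t_m\,g_m(t_m-\log\Lambda)\le\pi a+C\Lambda^{-2}. \tag{7.2}$$

### 7.3. Lower bound and proof of (ii)

We claim that, for real numbers $b<b'$ and every open set $O\subset\mathbb T$,
$$\liminf_{m\to\infty}\frac{t_m}{\varepsilon_m}\big|\{k\in O:\ b\varepsilon_m<\lambda_{j,m}(k)<b'\varepsilon_m\}\big|\ge\pi(b'-b)\operatorname{Per}(E_j;O). \tag{7.3}$$
We may assume $\operatorname{Per}(E_j)>0$. Define $r_m$ by $\omega(r_m)=(b'-b)\varepsilon_m$, so that $r_m\sim\pi(b'-b)\varepsilon_m/t_m$. Let
$$w_m(k)=\Big(1-r_m^{-1}\operatorname{dist}\big(k,\{\lambda_{j,m}\le b\varepsilon_m\}\big)\Big)_+.$$
By (4.4),
$$\mathbb 1(\lambda_{j,m}\le b\varepsilon_m)\le w_m\le\mathbb 1(\lambda_{j,m}<b'\varepsilon_m).$$
Hence $w_m\to\mathbb 1_{E_j}$ in $L^1$, and $|\nabla w_m|\le r_m^{-1}\mathbb 1(b\varepsilon_m<\lambda_{j,m}<b'\varepsilon_m)$ a.e. Lower semicontinuity of the total variation in $O$ proves (7.3).

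Define measures $\mathfrak n_m$ on $\mathbb R$ by
$$\int\psi\,d\mathfrak n_m=\frac{t_m}{\varepsilon_m}\tau\big(\Pi_m\psi(H_m/\varepsilon_m)\big).$$
The bound $\nu\le C/t$ of Proposition 6.3 says that $\int(1+u^2)^{-1}d\mathfrak n_m\le C$. Let $\mathfrak n$ be a vague limit point. By (7.3), the measure $\mathfrak n'=\mathfrak n-\pi a\,du$ is non-negative. By (7.2),
$$\int\phi(u/\Lambda)\,d\mathfrak n'(u)\le\frac C\Lambda\qquad\text{for all }\Lambda\ge1.$$
Letting $\Lambda\to\infty$ gives $\mathfrak n'=0$. So $\mathfrak n_m\to\pi a\,du$ vaguely. The weighted bound on $\mathfrak n_m$ controls the tails of $\psi$, and (4.2) removes the cut-off $\Pi_m$. This proves (ii).

### 7.4. End of the proof of (i)

Take $\gamma_m=\gamma_*$ and $T_m=0$, and consider the measures $(t_m/\varepsilon_m)\mathbb 1(|\lambda_j|<\varepsilon_m)\,dk$. By (ii), the sum over $j$ of their masses tends to $2\pi\sum_j\operatorname{Per}(E_j)$. Together with (7.3), this shows that each of them converges weakly to $2\pi\operatorname{Per}(E_j;\cdot)$.

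Let $\mathcal C\subset\Sigma_j$ be compact, and let $\mathcal C_r$ be its open $r$-neighborhood. If $\omega(r_m)=\varepsilon_m$, then $\mathcal C_{r_m}\subset\{|\lambda_j|<\varepsilon_m\}$ by (4.4). Covering $\mathcal C$ by balls centered on a maximal $r_m$-separated subset, we get
$$\mathcal H^2(\mathcal C)\le C\limsup_{m\to\infty}\frac{|\mathcal C_{r_m}|}{r_m}\le C\operatorname{Per}(E_j;\mathcal C).$$
The choice $\mathcal C=\Sigma_j$ shows that $\mathcal H^2(\Sigma_j)<\infty$. The perimeter measure is carried by $\partial^*E_j$, so inner regularity gives $\mathcal H^2(\Sigma_j\setminus\partial^*E_j)=0$. Finally $\partial^*E_j\subset\partial E_j\subset\Sigma_j$, since $\lambda_j$ is continuous. Theorem 3.2 is proved. ∎

## Appendix A. Proof of Lemma 4.1

Let $\chi\in C_c^\infty(\mathbb B(0,1))$ be radial, non-increasing and equal to $1$ near the origin. Put $K(p)=\chi(p)/(2\pi^2|p|^2)$. Then
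$$\frac1{|z|}=\int K(p)e^{-ip\cdot z}dp+w(z),\qquad|w(z)|\le\frac C{|z|(1+|z|)^3}.$$
Accordingly $Z^{-1}A=Y+R$, where
$$Y(k)=\int K(p)A(k+p)\,dp,\qquad R(x,y)=w(x-y)A(x,y).$$

Every periodic kernel $R$ satisfies
$$\|R(k)\|_{\rm op}\le\sum_{z\in\mathcal L}\|R\|_{L^2(\Omega\times(\Omega+z))}\le C\|(1+Z)^2R\|.$$
We apply this to $R$ and to $\delta_qR$, and use Hardy's inequality in $x$:
$$\|R\|_{\rm op}+|q|^{-1}\|\delta_qR\|_{\rm op}\le C\|Z^{-1}A\|\le C\|\sqrt{-\Delta}\,A\|.$$
Since $K\in L^{4/3}$ and $\|A(k)\|_{\rm op}^4\le\operatorname{Tr}A(k)^2$, Hölder's inequality gives $\|Y\|_{\rm op}\le C\|A\|^{1/2}$. This proves the first bound.

Now let $0\le A\le1$. The function $K(\cdot-q)-K$ has integral zero, so $\|\delta_qY\|_{\rm op}$ is at most the integral of its positive part. As $K$ is radial and non-increasing, this integral equals
$$\int_{|p\cdot q|<|q|^2/2}K(p)\,dp\le\frac1{2\pi}\int_{-|q|/2}^{|q|/2}\log\frac1{u^2}\,du=\frac{|q|}\pi\log\frac{2e}{|q|}.$$
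The second bound follows. ∎

## Appendix B. Proof of Lemmas 2.1 and 3.3

*Proof of Lemma 2.1.* Write $\mathcal T(\gamma)=\tau(-\Delta\gamma)$, so that $\|\sqrt{-\Delta}\,\gamma\|^2\le\mathcal T(\gamma)$. Hardy's inequality gives $X(\gamma)\le2(\varrho\,\mathcal T(\gamma))^{1/2}$. Gibbs' variational principle gives $\mathcal S(\gamma)\le\eta\mathcal T(\gamma)+C_\eta$ for every $\eta>0$, and the same bound holds for $|\tau(V\gamma)|$. Since $D\ge0$, both $\mathcal T$ and $\mathcal S$ are bounded on sublevel sets of $\mathcal F_T$, uniformly for $T\le1$.

Consider a sequence in $\Gamma$ with trace $\varrho$ and bounded $\mathcal T$. A subsequence converges weakly in $\mathfrak S_2$ to some $\gamma\in\Gamma$. We pass to the limit in each term.

The square roots of the densities are bounded in $H^1(\Omega)$, so the densities are precompact in $L^2(\Omega)$. Their limit is $\rho_\gamma$, as one sees by truncating in momentum. Hence the trace, the potential energy and the direct energy converge.

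The kernels are bounded in $H^1_{\rm loc}(\mathbb R^6)$. By Rellich's theorem, the part of $X$ coming from $1/M\le|x-y|\le M$ converges. The rest is at most $M^{-1}(\|\cdot\|^2+\|Z^{-1}\cdot\|^2)\le C/M$. So $X$ converges too.

Finally, $\frac12\mathcal T-T\mathcal S$ is convex and lower semicontinuous on $\mathfrak S_2$, hence weakly lower semicontinuous. Indeed, for $T>0$ it equals, up to a constant, $T$ times the fermionic relative entropy with respect to $f(-\Delta/2T)$, and Fatou's lemma applies in $k$. This proves existence.

Let $\gamma$ be a minimizer. Compare it with $\gamma+\eta(\gamma'-\gamma)$ and let $\eta\to0^+$. By (2.4) and the concavity of $\mathcal S$, $\gamma$ minimizes $\gamma'\mapsto\tau(H_\gamma\gamma')-T\mathcal S(\gamma')$ at fixed trace. The stated equations follow from Gibbs' principle if $T>0$, and from the bathtub principle if $T=0$. ∎

*Proof of Lemma 3.3.* Since $\mathcal E(\gamma_m)\le F(0)+CT_m$, the sequence is minimizing for $F(0)$. By the previous proof, a subsequence converges weakly to a ground state $\gamma_*$, and all the non-kinetic terms converge. So the kinetic energies converge as well. By Theorem 3.2(i), $\gamma_*$ is a projector. Therefore
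$$\|(1-\Delta)^{1/2}\gamma_m\|^2\le\tau((1-\Delta)\gamma_m)\longrightarrow\tau((1-\Delta)\gamma_*)=\|(1-\Delta)^{1/2}\gamma_*\|^2 .$$
It follows that $(1-\Delta)^{1/2}(\gamma_m-\gamma_*)\to0$ in $\mathfrak S_2$. Lemma 4.1 and the convergence of the densities in $L^2(\Omega)$ give $\|H_{\gamma_m}-H_{\gamma_*}\|_{\rm op}\to0$.

Let $\mathcal N$ be the integrated density of states of $\gamma_*$, and let $\eta>0$. If $\mu_m\ge\mu_*+2\eta$ along a subsequence, then $\varrho=\lim\tau(\gamma_m)\ge\mathcal N(\mu_*+\eta)$. If $\mu_m\le\mu_*-2\eta$ along a subsequence, then $\varrho\le\mathcal N(\mu_*-\eta)$. Both contradict (4.5). Hence $\mu_m\to\mu_*$. ∎
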